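# THE PAINLEVÉ EQUATIONS P1 AND P2 IN ANY NUMBER OF DEGREES OF FREEDOM

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We find all systems $\ddot q=\nabla U(q)+A(t)q+b(t)$ without movable branch points, where $U$ is a real polynomial in any number of variables and $A$ is symmetric. They are orthogonal sums of linear systems, of analogues of P1 built from a Euclidean Jordan algebra and a module over it, and of analogues of P2 built from an isoparametric submanifold. All their solutions are meromorphic. In the autonomous case this solves Kowalevskaya's problem for real polynomial potentials. For the analogues of P2 no Lax pair is used: a comparison with elliptic functions over a long but finite time is made global by the subharmonicity of the radius of meromorphy.

## 1. INTRODUCTION

Kowalevskaya asked which mechanical systems have only meromorphic solutions in complex time. Painlevé and Gambier asked which scalar equations of second order have no movable branch points. The two problems meet in Newton's equations with a polynomial force. In one degree of freedom the nonlinear answers are P1, P2 and their elliptic limits. With $n$ degrees of freedom the order is $2n$, and one has both to find the candidates and to prove that they have the Painlevé property.

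O. Costin and R. D. Costin [6] gave a proof of this property for P1 by showing that, where its solutions are large, the equation is equivalent to $y''=6y^2$. They argued that the property reflects a special structure of the equation, and noted that a classification in higher order was lacking. We determine this structure for Newton's equations in every dimension.

Singularity analysis has been applied to particular families of potentials, notably in two variables [17] and for even quartics in $n$ variables [13]. Many examples are known: the Hénon–Heiles system associated with KdV [10], the quartic potentials attached to symmetric spaces [11], and matrix versions of P1 and P2 [1], [2], [3]. Jordan algebras entered the theory of multicomponent KdV equations in [19]. To our knowledge, there is no published classification valid for all polynomial potentials.

The necessary conditions are obtained at the maxima of the leading form on the unit sphere. There the compatibility conditions of the Laurent series can be differentiated along the manifold of maxima, and they become geometric statements. The study of cubic forms through extremal idempotents is familiar from [15], and the link between isoparametric hypersurfaces and triple systems from [7].

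For the converse, in the quartic case, we follow [6] in comparing the system with elliptic equations. Since the elliptic parameters drift slowly, as in Boutroux's asymptotics, a perturbation of size $\eta$ leaves the solution meromorphic in a disk of radius $c/|\eta|$. The logarithm of the radius of meromorphy is superharmonic in $\eta$, and the maximum principle then forces the radius to be infinite. In the cubic case we use a Lax pair and a Birkhoff factorization, in the spirit of [14].

## 2. MAIN RESULTS

Let $E$ be a finite-dimensional Euclidean space. Its scalar product is extended bilinearly to $E_{\mathbb C}$. We consider

$$(2.1)\qquad \ddot q=\nabla U(q)+A(t)q+b(t),\qquad q\in E_{\mathbb C}.$$

Here $U=U_3+\dots+U_d$ is a real polynomial with homogeneous parts $U_k$. The symmetric operator $A(t)$ and the vector $b(t)$ are holomorphic in a simply connected domain $D$.

We call a system *unbranched* if every point of $D$ has a neighborhood in which any solution that can be continued along a closed path returns to its initial germ.

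**Blocks of type P1.** Let $J$ be a simple Euclidean Jordan algebra [8], with unit $1$ and a scalar product satisfying $\langle uv,w\rangle=\langle u,vw\rangle$. Let $R$ be a Euclidean space, possibly zero, and let $\rho$ be a linear map from $J$ to the symmetric operators on $R$, with $\rho(1)=1$ and $\rho(u^2)=\rho(u)^2$. Define $\mu:R\to J$ by $\langle\mu(y),u\rangle=\langle\rho(u)y,y\rangle$. The block is

$$(2.2)\qquad \ddot u=6u^2+\mu(y)+\alpha t\,1+c,\qquad \ddot y=(2\rho(u)+K)y,$$

where $\alpha\in\mathbb C$, $c\in J_{\mathbb C}$, and $K$ is a constant symmetric operator on $R_{\mathbb C}$ commuting with $\rho(J)$.

**Blocks of type P2.** A *frame* of a real quartic form $\Phi$ is an orthonormal family $(e_i)$ such that
$$\nabla\Phi\Big(\sum x_ie_i\Big)=2\sum x_i^3e_i\quad\text{for all }x_i.$$
Let $M$ be the set of all vectors occurring in frames. We call $\Phi$ *simple* if every real vector lies in the span of a frame and $M/\{\pm1\}$ is connected. The block is

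$$(2.3)\qquad \ddot q=\kappa\nabla\Phi(q)+(\alpha t+K)q+b,$$

where $\Phi$ is simple, $\kappa\ne0$ is real and $\alpha\in\mathbb C$. The symmetric operator $K$ and the vector $b$ are complex constants subject to the linear conditions

$$(2.4)\qquad Ke\in\mathbb Ce+(T_eM)_{\mathbb C},\qquad b\perp T_eM\qquad(e\in M).$$

That $M$ is a manifold is shown in Lemma 10.

**Theorem 1.** *The following are equivalent.*

*(i) The system (2.1) is unbranched.*

*(ii) All its solutions are meromorphic in $D$.*

*(iii) After a holomorphic translation $q\mapsto q+s(t)$, it is an orthogonal direct sum of a linear system and of blocks (2.2) and (2.3).*

**Corollary 2.** *Let $V$ be any real polynomial on $\mathbb R^n$. All complex solutions of $\ddot q=-\nabla V(q)$ are meromorphic if and only if, after a real translation, the system is an orthogonal sum of a linear system and of blocks (2.2), (2.3) with real coefficients and $\alpha=0$.*

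Indeed, the translations made in the proof are real and constant when $A$ is.

**Remark 3.** Simple forms include $\frac12\operatorname{tr}q^4$ on a simple Euclidean Jordan algebra, where $b$ may be any multiple of $1$, and $\frac12\operatorname{tr}(qq^*)^2$ on rectangular matrices.

Further examples come from Clifford systems [9]. Let $P_0,\dots,P_m$ be anticommuting symmetric involutions, with $m\ge1$ and $\dim E>2m+2$, and put
$$\Phi^+=\tfrac14\Big(|q|^4+\sum\langle P_iq,q\rangle^2\Big),\qquad \Phi^-=\tfrac34|q|^4-\Phi^+.$$
For $\Phi^+$, condition (2.4) allows $K$ to be a combination of the $P_i$ plus an operator commuting with them. For $\Phi^-$ it allows any $K$ anticommuting with them.

By Lemma 10 every simple form comes from an isoparametric submanifold, and these have been classified [4], [20]. The proofs do not use that classification.

**Remark 4.** The reality of $U$ is used throughout. We make no claim about complex $U$ or indefinite scalar products.

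The implication (ii)$\Rightarrow$(i) is obvious. In §3.1 we see that (i) forces $d\le4$. The theorem then follows from four propositions.

**Proposition 5.** *If $d=3$ and (2.1) is unbranched, then after a translation it is an orthogonal sum of a linear system and of blocks (2.2).*

**Proposition 6.** *If $d=4$ and (2.1) is unbranched, then after a translation it is an orthogonal sum of blocks (2.3) and of an unbranched system (2.1) with $U=U_3$.*

**Proposition 7.** *All solutions of (2.3) are meromorphic in $\mathbb C$.*

**Proposition 8.** *All solutions of (2.2) are meromorphic in $\mathbb C$.*

## 3. PROOFS

### 3.1. Local consequences of the absence of branching

The restriction of an unbranched system to an invariant subspace is unbranched. So is a direct summand, since its solutions can be completed by a local holomorphic solution of the other summands.

If the system satisfied by $\epsilon^{w_i}q_i(t_0+\epsilon t)$ has a limit as $\epsilon\downarrow0$, the limit is unbranched, by continuous dependence along closed paths. This is Painlevé's $\alpha$-method. In particular $\ddot q=\nabla U_d(q)$ is unbranched.

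Put $w=2/(d-2)$. Rescaling $t$ multiplies $U_d$ by any nonzero real number, so we may *normalize* the maximum of $U_d$ on the unit sphere to be $w(w+1)/d$. A maximum point $e$ then satisfies

$$(3.1)\qquad \nabla U_d(e)=w(w+1)e.$$

Thus $e\,t^{-w}$ solves the homogeneous system. Hence $w$ is an integer, and $d=3$ or $4$.

The next lemma is the Painlevé test in the form we need; compare [5]. In it the terms of degree less than $d$ in the potential may have arbitrary holomorphic coefficients.

**Lemma 9.** *Suppose the system is unbranched. Let $e\in E\setminus\{0\}$ satisfy (3.1), let $H$ be the Hessian of $U_d$ at $e$, and let $\tau=t-t_0$ with $t_0\in D$.*

*(i) The eigenvalues of $H$ are of the form $j(j+1)$, $j=0,1,2,\dots$*

*(ii) Near $e$ the real solutions of (3.1) form a manifold with tangent space $\ker(H-w(w+1))$.*

*(iii) There is a solution $q=\sum_{k\ge0}q_k\tau^{k-w}$ with $q_0=e$, in which the projection of each $q_k$, $k\geq1$, on $N_k=\ker\big(H-(k-w)(k-w-1)\big)$ is prescribed arbitrarily.*

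*Proof.* Put $q=\tau^{-w}Q$ and let primes denote derivatives in $\log\tau$. Then
$$Q''-(2w+1)Q'+w(w+1)Q=\nabla U_d(Q)+O(\tau),\qquad \tau'=\tau .$$
This is a holomorphic vector field near the equilibrium $(Q,Q',\tau)=(e,0,0)$, which we take as origin. Let $\varphi^s$ be its flow and $\Lambda$ its linear part. Absence of branching gives $\varphi^{2\pi i}=\mathrm{id}$. Therefore $\Lambda$ is diagonalizable with integer eigenvalues, which proves (i).

The map $F=\int_0^1e^{-2\pi is\Lambda}\varphi^{2\pi is}\,ds$ is tangent to the identity, preserves $\tau$, and conjugates the field to $\Lambda$. So the equilibria form a complex manifold tangent to $\ker\Lambda$. Its real points give (ii).

For (iii) take $F^{-1}(\sum_{k\ge1}\xi_k\tau^k)$, where $\xi_k\in\ker(\Lambda-k)$ and $\xi_1$ has $\tau$-component $1$. Adding $(v,kv,0)$, $v\in N_k$, to $\xi_k$ adds $v$ to $q_k$ and leaves the earlier coefficients unchanged. ∎

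The coefficients satisfy recurrences
$$\big((k-w)(k-w-1)-H\big)q_k=r_k(q_0,\dots,q_{k-1}).$$
By (iii), $r_k\perp N_k$ for all choices of the earlier free parameters. We call this *condition $k$*. We write $A=\sum A_j\tau^j$ and $b=\sum b_j\tau^j$.

Let $U_d$ be normalized, and let $M$ be a connected component of its set of maximum points on the sphere. The solutions of (3.1) are the critical points of $U_d-\frac12w(w+1)|q|^2$, and the critical value determines $|q|$. So the manifold in (ii) consists of maximum points. Thus $M$ is a compact manifold, and for $e\in M$

$$(3.2)\qquad T_eM=\ker(H-w(w+1)),\qquad H\le w(w+1)\ \text{ on }e^\perp .$$

### 3.2. Proof of Proposition 5

Write $\nabla U_3(q)=6q^2$. This defines a commutative product on $E$ whose multiplication operators $L_q$ are symmetric. In Steps 1–4 we prove the following by induction on $\dim E$.

(∗) *If $\ddot q=6q^2$ is unbranched, then $E=J\oplus R$ orthogonally, where the subalgebra $J$ is a Euclidean Jordan algebra, $R^2\subset J$, and $\rho(u)=6L_u|_R$ satisfies $\rho(u^2)=\rho(u)^2$.*

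If the product is zero, take $J=0$. Otherwise normalize it, which does not affect (∗), and let $e\in M$. Then $e^2=e$ and $H=12L_e$. By Lemma 9 and (3.2), $e^\perp=W\oplus Y\oplus Z$, where $L_e$ equals $\frac12,\frac16,0$ respectively, and $W=T_eM$.

*Step 1: Multiplication rules.* Here $r_k=6\sum_{0<i<k}q_iq_{k-i}$, and
$$N_1=N_4=Y,\qquad N_2=N_3=Z,\qquad N_5=W,\qquad N_6=\mathbb Re.$$
Let $q_1=a\in Y$. Condition 2 gives $Y^2\perp Z$. Varying $q_2$ in condition 3 gives $YZ\perp Z$. Condition 5 is $aq_4+q_2q_3\perp W$. Varying $q_4$ in it gives $Y^2\perp W$, and taking $a=0$ gives $Z^2\perp W$. Hence $Z$ and $\mathbb Re\oplus Y$ are subalgebras, and $YZ\subset W$.

If $Y\ne0$, let $a$ maximize $\langle a^2,a\rangle$ on the unit sphere of $Y$, so that $6a^2=e+ka$ with $k$ real. On the plane $q=xe+ya$ the system is
$$\ddot x=6x^2+y^2,\qquad \ddot y=2xy+ky^2 .$$
With $y_1=1$ we find
$$x_2=-\tfrac1{12},\quad y_2=-\tfrac k2,\quad x_3=\tfrac k{12},\quad y_3=\tfrac1{12}+\tfrac{k^2}2 .$$
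Condition 4 reads
$$2x_3+2x_2y_2+k(2y_3+y_2^2)=\tfrac5{12}k(1+3k^2)=0 .$$
So $k=0$, and $a^2=\frac16|a|^2e$ for all $a\in Y$.

*Step 2: $W^2\subset\mathbb Re\oplus Z$.* These rules hold at every point of $M$. We differentiate them along a curve $e(s)\in M$ with $e(0)=e$ and $e'(0)=v\in W$. From $e(s)^2=e(s)$ we get $(1-2L_e)e''=2v^2$, so $v^2\perp W$.

For a unit vector $a\in Y$ write $av=Bv+Cv$, with $B:W\to W$ symmetric and $C:W\to Z$. Then $az=C^Tz$ for $z\in Z$. Extend $a$ to unit vectors $a(s)\in Y_{e(s)}$ with $a'(0)\perp Y$. Differentiating $ea=a/6$ gives $a'=-3Bv+6Cv$. Differentiating $a^2=e/6$ then gives
$$CB=0,\qquad 12C^TC-6B^2=\tfrac16 .$$
Thus $36B^3+B=0$. Since $B$ is real and symmetric, $B=0$.

It follows that the orthogonal map $\sigma_e$, equal to $1$ on $\mathbb Re\oplus Z$ and to $-1$ on $W\oplus Y$, is an automorphism of the algebra.

*Step 3: Construction of $J$.* For $z\in Z$ write $vz=\frac12S_zv+\frac16D_zv$, with $S_z:W\to W$ symmetric and $D_z:W\to Y$. Then $az=\frac16D_z^Ta$ for $a\in Y$. For any curve $z(s)\in Z_{e(s)}$, the relation $ez=0$ gives $z'=-S_zv-D_zv$ modulo $Z$. Applying this also to $z(s)^2$ we get

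$$(3.3)\qquad S_{z^2}=S_z^2+\tfrac13D_z^TD_z,\qquad D_{z^2}=\tfrac13D_zS_z .$$

If $z$ is idempotent, the first equation gives $0\le S_z\le1$. The second then gives $D_z=0$, so $S_z$ is a projection.

By induction $Z=J'\oplus R'$ as in (∗). Since $J'$ is spanned by idempotents, $D_z=0$ on $J'$. Let $f$ be the unit of $J'$ ($f=0$ if $J'=0$). The space $R'$ is spanned by vectors $z$ with $fz=0$ or $fz=z/6$. In the first case $z^2=0$, so $S_z=0$ by (3.3). In the second, polarizing (3.3) gives $S_fS_z+S_zS_f=\frac13S_z$. As $S_f$ is a projection, again $S_z=0$.

Put $J=\mathbb Re\oplus W\oplus J'$ and $R=Y\oplus R'$. The rules obtained so far give $J^2\subset J$, $R^2\subset J$ and $J'Y=0$.

*Step 4: Proof of (∗).* By (3.2) applied to the subalgebra $J$, its manifold of maxima through $e$ is compact and has the same dimension as $M$. Hence $M\subset J$.

For $p\in M$, the automorphism $\sigma_p$ is a polynomial in $L_p$, so it preserves $J$. It induces on $M$ the geodesic symmetry at $p$. These automorphisms therefore generate a group transitive on $M$.

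Any $u\in J$ is normal to $M$ at a maximum point of $\langle u,\cdot\rangle$. So an automorphism preserving $J$ moves $u$ into $\mathbb Re\oplus J'$. There $u$ is a combination of mutually annihilating idempotents. Also $\rho(u^2)=\rho(u)^2$, because $\rho(xe+z)$ equals $x$ on $Y$ and $\rho(z)$ on $R'$.

Thus $J$ is power-associative. By Lemma 9(i), $\operatorname{tr}L_p>0$ for each nonzero idempotent $p$. So $\operatorname{tr}L_{u^2}>0$ for $0\ne u\in J$, and $J$ is formally real. A finite-dimensional commutative, power-associative, formally real algebra is a Euclidean Jordan algebra [12]. This proves (∗).

*Step 5: A translation makes $A$ vanish on $J$.* Now let $e$ be any primitive idempotent of $J$. In terms of its Peirce spaces,
$$W=J_{1/2}(e),\qquad Y=\rho(e)R,\qquad Z=J_0(e)\oplus\ker\rho(e).$$
Moreover $Y^2\subset\mathbb Re$, since $\rho(e)\rho(u)\rho(e)=0$ for $u\in J_{1/2}(e)\oplus J_0(e)$. For the full system, $r_k$ acquires the terms $\sum_jA_jq_{k-2-j}+b_{k-4}$.

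With $q_1=0$, condition 2 says $Ae\perp Z$. Write $A1=s_J+s_R$ according to $J\oplus R$. Let $u=\sum x_ie_i$, with mutually annihilating primitive idempotents $e_i$ of sum $1$. Then
$$\langle Au,u\rangle=\sum x_i^2\langle Ae_i,1\rangle=\langle u^2,s_J\rangle ,$$
and the $R$-component of $Ae_i$ is $\rho(e_i)s_R$. Hence $Au=(s_J+6s_R)u$ for all $u\in J$. Taking $q+\frac1{12}(s_J+6s_R)$ as the new variable makes $A=0$ on $J$.

*Step 6: The remaining conditions.* Take $q_1=a\in Y$ and set the other free parameters to zero. Then $q_2\in\mathbb Ce$, and condition 3 gives $A_0a\in Y$. So $A$ commutes with $\rho(J)$, and $q_3\in Y$.

Condition 4 now gives $A_1a+b_0\perp Y$. Hence $A$ is constant on $\rho(1)R$, and $b\perp\rho(1)R$.

With $a=0$, conditions 5 and 6 give $b_1\perp W$ and $b_2\perp e$. The primitive idempotents of a simple ideal of $J$ span it, and form a connected manifold with tangent spaces $W$. So the component of $b$ in this ideal has the form $\alpha t\,1+c$.

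The system therefore splits into one block (2.2) for each simple ideal, and a linear system on $\ker\rho(1)$. ∎

### 3.3. Quartic forms with frames

**Lemma 10.** *Let $U_4$ be a real quartic form. Suppose that each $q\in E$ lies in the span of some orthonormal family $(e_i)$ with*

$$(3.4)\qquad \nabla U_4\Big(\sum x_ie_i\Big)=2\sum\kappa_ix_i^3e_i,\qquad \kappa_i\in\mathbb R .$$

*Then $E=E_0\oplus E_1\oplus\cdots$ orthogonally, and $U_4$ is a sum of nonzero multiples of simple forms on $E_1,E_2,\dots$ Every simple form $\Phi$ has the following properties.*

*(i) There is a compact connected analytic submanifold $N$ whose normal bundle has a parallel basis $e_1,\dots,e_r$ that is a frame at each point. The spans of these frames cover the space.*

*(ii) There is an orthogonal splitting $TN=\bigoplus E_\ell$, indexed by some of the linear forms $\ell=x_i$, $x_i\pm x_j$. On $E_\ell$ the differential of $\sum x_ie_i$ is a nonzero constant times $\ell(x)$. If $r\ge2$, each index occurs in some $\ell=x_i\pm x_j$.*

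*(iii) Let $n_\ell$ be a unit normal to $\ker\ell$ in the span of the frame. A rotation of $\mathbb Rn_\ell\oplus E_\ell$, extended by the identity, takes the frame to another frame of the family (i), with the same space $\mathbb Rn_\ell\oplus E_\ell$.*

*(iv) $M$ is an analytic submanifold. At $e\in M$ the Hessian of $\Phi$ is $6$ on $e$, $2$ on $Y=T_eM$, and $0$ on the orthogonal complement $Z$ of these. Each $z\in Z$ lies in the span of a frame containing $e$.*

*Proof.* Define polynomial vector fields
$$X_0=q,\qquad X_1=\tfrac12\nabla U_4,\qquad X_{k+1}=DX_k\,X_1/(2k+1),$$
and put $p_k=\langle X_k,q\rangle$. On the span of a family (3.4), $X_k=\sum\kappa_i^kx_i^{2k+1}e_i$. Therefore, everywhere,
$$\langle X_k,X_l\rangle=p_{k+l},\qquad DX_k\,X_l=(2k+1)X_{k+l}.$$
By induction, differentiating $p_{k+1}=\langle X_k,X_1\rangle$, we get $\nabla p_k=(2k+2)X_k$. Also, if $\xi$ is a constant linear combination of the $X_l$, so is $X_k\circ\xi$.

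Choose $q^0=\sum x_ie_i$ where the span $\mathfrak a$ of the $X_k$ has maximal dimension $r$. By Vandermonde's formula, $X_0,\dots,X_{r-1}$ are a basis of $\mathfrak a$. Another basis consists of the partial sums of $\sum x_ie_i$ over equal values of $\kappa_ix_i^2$. Once normalized, it satisfies (3.4), with at most one $\kappa_i$ equal to zero. From now on $e_1,\dots,e_r$ denotes this basis.

Let $N$ be the component through $q^0$ of the common level set of all the $p_k$. The Gram matrix of the $X_k$ is constant on $N$, and $r$ is maximal. So $N$ is a compact submanifold, with normal basis $X_0,\dots,X_{r-1}$. These fields are parallel, since $\langle DX_kv,X_l\rangle=\langle v,DX_kX_l\rangle=0$ for tangent $v$.

For a parallel normal field $\xi$ we have on $N$
$$X_k(q+s\xi(q))=\sum_{l<r}m_{kl}(s)X_l(q),\qquad k<r,$$
where the matrix $m(s)$ is polynomial, independent of $q$, and $m(0)=1$. When $\det m(s)\ne0$, the point $q$ is a polynomial function of $q+s\xi(q)$, so the latter map is an immersion. The principal curvatures along $\xi$ thus lie in a fixed finite set, and are constant. This means that $N$ is isoparametric. Since $X_1\circ\xi$ is parallel, the parallel extensions of the $e_i$ satisfy (3.4) with constant $\kappa_i$.

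We use the following facts on compact isoparametric submanifolds of spheres [16, Ch. 6].

- The normal spaces cover $E$, and the images of parallel normal fields are embedded submanifolds, equal or disjoint.
- $TN$ splits into curvature distributions $E_\ell$, indexed by linear forms on $\mathfrak a$, on which differentials act as in (ii).
- The leaves of $E_\ell$ are round spheres, along which parallel transport is the rotation in (iii).
- The reflections in the hyperplanes $\ker\ell$ generate a finite group $\mathcal W$. An orthogonal $\mathcal W$-invariant splitting of $\mathfrak a$ extends to an orthogonal splitting of $E$ in which $N$ is a product.

Transport to the antipode on a leaf of $E_\ell$ is the reflection in $\ker\ell$. So $\mathcal W$ preserves $\sum\kappa_ix_i^4$. It then preserves $\prod_{\kappa_i\ne0}x_i^2$, a multiple of the product of the generically nonzero Hessian eigenvalues. Hence its reflections are $x_i\mapsto-x_i$, or $x_i\leftrightarrow\pm x_j$ with $\kappa_i=\kappa_j$.

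Group the indices linked by reflections of the second kind. This gives the splitting of $E$. In each summand with $\kappa\neq0$ the connected sets $e_i(N)$ agree up to sign, and together with their negatives they make up $M$. So the form there is a multiple of a simple one. A simple form has only one summand, which proves (i)–(iii).

Differentiating (3.4) along $E_\ell$ shows that the Hessian of $\Phi$ at $\sum x_ie_i$ equals $2\ell(x_1^3,\dots,x_r^3)/\ell(x)$ on $E_\ell$. This gives the eigenspaces in (iv).

Finally, write $e+\epsilon z=\sum x_ie_i$ with $\epsilon\ne0$ small. Both $\sum x_i^2$ and $\sum x_i^4$ are close to $1$, so some $\pm e_i$ is close to this vector, and the difference is normal to $M$ at $\pm e_i$. By uniqueness in a tubular neighborhood, $\pm e_i=e$. ∎

### 3.4. Proof of Proposition 6

Write $\nabla U_4=T(q,q,q)$ and $\nabla U_3=B(q,q)$, with $T$ and $B$ symmetric.

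*Step 1: $U_4$ satisfies the hypothesis of Lemma 10.* Consider the homogeneous system, normalized, and let $e$ belong to a component of the set of maxima. By Lemma 9 and (3.2), $e^\perp=Y\oplus Z$, where $H=3T(e,e,\cdot)$ equals $2$ and $0$ respectively. Here
$$N_1=N_2=Z,\qquad N_3=Y,\qquad N_4=\mathbb Re .$$
Let $q_1=a\in Z$. Conditions 2 and 3 are
$$T(e,a,a)\perp Z,\qquad 6T(e,a,q_2)+T(a,a,a)\perp Y .$$
Varying $q_2$ gives $T(e,a,Z)\perp Y$. Since also $T(e,a,a)\perp e$, we get $T(e,Z,Z)=0$. Then $q_2\in Z$, and so $T(a,a,a)\in Z$. Thus
$$\nabla U_4(xe+z)=2x^3e+\nabla U_4(z),\qquad \nabla U_4(z)\in Z\qquad(z\in Z).$$
Every $q$ is normal to the manifold of maxima at some point $e$, and then $q\in\mathbb Re\oplus Z$. Induction on the dimension, applied to the invariant subspace $Z$, gives (3.4).

We now use the splitting of Lemma 10. When working in a summand $E_j$, $j\ge1$, we rescale $t$ so that $U_4|_{E_j}=\Phi$ is simple. For $e\in M$, the kernel $Z$ of $H$ contains all the other summands.

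*Step 2: $U_3$ is diagonal on frames.* For the full system, condition 1 is $B(e,e)\perp Z$. Condition 2 is
$$3T(e,q_1,q_1)+2B(e,q_1)+A_0e\perp Z .$$
Varying $q_1$ in $Z$ and using $T(e,Z,Z)=0$ gives $B(e,Z)\perp Z$. Hence $U_3(xe+z)=x^3U_3(e)+U_3(z)$. So $U_3$ is the sum of its restrictions to $E_0,E_1,\dots$, and on frames

$$(3.29)\qquad U_3\Big(\sum x_ie_i\Big)=\sum x_i^3f_i,\qquad f_i=U_3(e_i).$$

We show next that $U_3|_{E_j}$ is a directional derivative $\partial_s\Phi$.

*Step 3: The case $r\ge2$.* The cubics $\partial_s\Phi$ satisfy (3.29) and form a space of dimension $\dim E_j$. The Laplacian maps cubics to linear forms. It therefore suffices to show that a harmonic cubic $U_3$ on $E_j$ satisfying (3.29) vanishes.

Let $\ell=x_i-x_k$ and $p=(e_i+e_k)/\sqrt2$. By Lemma 10(iii), for $v\in\mathbb Rn_\ell\oplus E_\ell$,
$$2\sqrt2\,U_3(up+v)=f_+(u+|v|)^3+f_-(u-|v|)^3,$$
where $f_\pm$ depend only on $v/|v|$. The coefficients of $u^3$ and $u^2$ show that $f_++f_-$ is a constant $\gamma$, and that $|v|(f_+-f_-)$ is a linear form $\lambda(v)$. The right side is then
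$$\gamma(u^3+3u|v|^2)+\lambda(v)(3u^2+|v|^2).$$
So the second derivative of $U_3$ at $e_i$ along a unit vector of $E_\ell$ is $2f_i+f_k$. For $\ell=x_i+x_k$ it is $2f_i-f_k$.

Put $P=\mathbb Re_i\oplus E_{x_i}$, where absent spaces $E_\ell$ are taken to be zero. We obtain
$$0=\Delta U_3(e_i)=\Delta_PU_3(e_i)+\sum_{k\ne i,\ \pm}(\dim E_{x_i\mp x_k})(2f_i\pm f_k).$$
If $\dim P>1$, move $e_i$ over the unit sphere of $P$, keeping the other $e_k$ fixed. Since $\Delta_PU_3$ is linear, $U_3$ is affine on this sphere. Being odd, it is linear there.

In all cases, then, $U_3|_P$ is $|q|^2$ times a linear form, and $\Delta_PU_3(e_i)=(2\dim P+4)f_i$. Choosing $i$ with $|f_i|$ maximal in the last display shows that all the $f_i$ vanish.

*Step 4: The case $r=1$.* Now $\Phi=\frac12|q|^4$, and we must show that $|q|^2$ divides $U_3|_{E_j}$. If it does not, $U_3$ is nonzero at some isotropic vector. Then in suitable orthonormal coordinates, with $z=q_1+iq_2$ and $\zeta=q_1-iq_2$, it contains the monomial $z^3$.

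Give $z$, $\zeta$ and the other coordinates the weights $\frac43,\frac23,1$, and apply the $\alpha$-method. After rescaling $z$ and $\zeta$ by reciprocal factors, the limit has the subsystem
$$\ddot z=2z^2\zeta,\qquad \ddot\zeta=2z\zeta^2+6z^2 .$$
By Lemma 9 it has a Laurent solution with leading coefficients $(1,1)$. The recurrences give
$$z=\tau^{-1}+1+4\tau+\cdots,\qquad \zeta=\tau^{-1}-2-5\tau+\cdots .$$
So $z^3$ has residue $15$. This is impossible, since $6z^3$ is the derivative of $z\dot\zeta-\zeta\dot z$.

A real translation therefore removes $U_3$ from $E_1,E_2,\dots$

*Step 5: The terms $A$ and $b$.* Take $q_1=0$. Then $Hq_2=-A_0e$, so $Ae\perp Z$. Since $M$ spans $E_j$, the operator $A$ preserves each $E_j$, and the system splits.

Condition 3 is $A_1e+b_0\perp Y$. Using it at $e$ and at $-e$ gives $b\perp Y$ and $\dot Ae\in\mathbb Ce$. As $M/\{\pm1\}$ is connected, $\dot A$ is scalar on $E_j$.

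Condition 4 is
$$\langle 3T(e,q_2,q_2)+A_0q_2+A_2e+b_1,\,e\rangle=0 .$$
Its first two terms cancel, because $Hq_2=-A_0e$. Using $\pm e$ again, we find $\ddot A=0$ and $\dot b=0$ on $E_j$. This gives (2.3) and (2.4). ∎

### 3.5. Proof of Proposition 7

We may take $\kappa=1$. The triples $\nu=(K,\alpha,b)$ satisfying (2.4) form a vector space, on which a shift of time acts by $K\mapsto K+\alpha t_0$. So it suffices to consider initial data at $t=0$.

We use two classical results of E. E. Levi and Rothstein [18, Ch. 1].

(L1) Let $f(t,\zeta)$ be holomorphic for $t$ near a circle and $\zeta$ in a ball of $\mathbb C^m$. If $f(\cdot,\zeta)$ extends meromorphically to the disk for all $\zeta$ in a nonempty open set, then it does so for all $\zeta$.

(L2) Let $f(t,\eta)$ be holomorphic near $\{0\}\times\mathbb C$. Let $\mathcal R(\eta)$ be the radius of the largest disk about $0$ in which $f(\cdot,\eta)$ is meromorphic, and let $\mathcal R_*\le\mathcal R$ be its lower semicontinuous regularization. Then $-\log\mathcal R_*$ is subharmonic or identically $-\infty$.

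*Step 1: A simple pole with residue $e\in M$ persists under small changes of the initial data and of $\nu$.* We check that all compatibility conditions hold. By Lemma 10(iv), $T(e,Z,Z)=0$ and $T(Z,Z,Z)\subset Z$. Let $q_1=a\in Z$. Then $Hq_2=-A_0e$ is solvable by (2.4).

Condition 3 reduces to $6T(e,a,q_2)+A_0a\perp Y$. Differentiate the identities $Ha=0$ and $\langle A_0e,a\rangle=0$ along a curve in $M$ with velocity $y\in Y$:
$$6T(e,y,a)+Ha'=0,\qquad \langle A_0y,a\rangle+\langle A_0e,a'\rangle=0 .$$
Hence $\langle6T(e,a,q_2),y\rangle=\langle A_0e,a'\rangle=-\langle A_0a,y\rangle$, as required.

For condition 4, let $q$ be the series truncated after $q_3$, and let $V(t,q)$ be the potential of (2.3). Then $\ddot q-\nabla V=-r_4\tau+O(\tau^2)$, and
$$\frac d{dt}\Big(\tfrac12\langle\dot q,\dot q\rangle-V\Big)=\langle\dot q,\ddot q-\nabla V\rangle-\tfrac\alpha2\langle q,q\rangle .$$
Taking residues gives $\langle e,r_4\rangle=\alpha\langle e,a\rangle=0$.

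These identities persist for $e$ in a local complexification of $M$. For each $\nu$ we thus have Laurent solutions depending on $t_0$, on $e$, and on the free parts of $q_1,\dots,q_4$. That makes $2+2\dim Y+2\dim Z=2\dim E$ parameters. By the usual majorant argument for Fuchsian systems, the series converge locally uniformly in the parameters.

Map these parameters and $\nu$ to $(q,\dot q,\nu)$ at a fixed time near the pole. This map is holomorphic and injective between manifolds of equal dimension, hence open. The claim follows.

*Step 2: Solutions near a frame solution.* A *frame solution* is $\sum x_i(t)e_i$, with $\ddot x_i=2x_i^3$ and $\nu=0$. Suppose it is finite at $t=0$. We claim that all solutions with nearby data and small $\nu$ are meromorphic in $|t|\le3$.

Choose a larger circle, and a path from $0$ to it, both free of poles. Solutions whose data and $\nu$ lie in a small ball can be continued along the path and around the circle.

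This ball contains a frame solution $\sum x_i(t+\delta_i)e_i$ in which no two $x_i$ have a common pole in the disk. Its poles are simple, with residues $\pm e_i$. By Step 1, the solutions are meromorphic in the disk on an open subset of the ball. By the identity theorem they are single-valued around the circle throughout the ball, and (L1) proves the claim.

*Step 3: Slow variables.* Let $\theta$ be analytic coordinates on $N$, centered at some point and extended to small complex values. By Lemma 10(ii), $q=\sum x_ie_i(\theta)$ is a local change of coordinates wherever all $\ell(x)\ne0$. Let $\pi$ and $I$ be the momenta conjugate to $x$ and $\theta$. Since $\partial_\theta q$ is orthogonal to the frame, the Hamiltonian is
$$\sum h_i+O(|I|^2)+O(|\nu|),\qquad h_i=\tfrac12(\pi_i^2-x_i^4).$$
On compact subsets of the chart, and for bounded $t$,

$$(3.30)\qquad |\dot I|+|\dot h|=O(|I|^2+|\nu|),\qquad |\dot\theta|=O(|I|).$$

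Fix distinct nonzero values $h_i^0$. The frame solutions with $h=h^0$ are the orbits of a linear flow on a compact product of elliptic curves. No $\ell(x(t))$ vanishes identically on an orbit. By compactness there is $\sigma$ such that, within any time disk of radius $\frac14$, every orbit visits the interior of
$$\mathcal K=\{(x,\pi):\ |x_i|,|\pi_i|\le\sigma,\ \ |\ell(x)|\ge1/\sigma\ \text{for all }\ell\}.$$

We claim that there are $\delta,C>0$ with the following property. Suppose that at $t=0$ we have $(x,\pi)\in\mathcal K$ and $|h-h^0|,|\theta|,|I|,|\nu|\le\delta$. Then the solution is meromorphic in $|t|\le3$. Moreover, for each $|t_*|\le2$ there is $t_1$ with $|t_1-t_*|<\frac14$ and $(x,\pi)(t_1)\in\mathcal K$, and the increments from $0$ to $t_1$ satisfy

$$(3.31)\qquad |\Delta I|+|\Delta h|\le C(|I|^2+|\nu|),\qquad |\Delta\theta|\le C(|I|+|\nu|).$$

Indeed, consider first $h=h^0$ and $\theta=I=\nu=0$. Choose $t_1$ at which the orbit is in the interior of $\mathcal K$. Join $0$ to $t_1$ in $|t|<3$ by a path avoiding the poles and the zeros of the $\ell(x(t))$. The same path serves for nearby data and nearby $t_*$. There Step 2 gives meromorphy, and (3.30) gives (3.31). Compactness of $\mathcal K\cap\{h=h^0\}$ and of $\{|t_*|\le2\}$ proves the claim.

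*Step 4: Meromorphy for a long time.* Fix $(K,\alpha,b)$. Fix also initial data with $(x,\pi)$ in the interior of $\mathcal K$, with $|h-h^0|,|\theta|<\delta/2$, and with $I$ arbitrary. Such data form a nonempty open set $\Omega$. Write them as $(q,\,p_\parallel+p_\perp)$, where $p_\parallel$ lies in the span of the frame and $p_\perp$ is orthogonal to it.

For $\eta\in\mathbb C$, let $\mathcal R(\eta)$ be the radius of meromorphy of the solution with data and parameters
$$(q,\ p_\parallel+\eta p_\perp),\qquad (\eta^2K,\ \eta^3\alpha,\ \eta^2b).$$
For small $\eta$ we have $|I|\le C_0|\eta|$ initially. The parameters shifted to any time $|t|\le1/|\eta|$ satisfy $|\nu|\le C_0|\eta|^2$.

Apply Step 3 repeatedly along a ray, aiming at the points $ke^{i\phi}$, $k=1,2,\dots$ As long as $|I|\le2C_0|\eta|$, each step changes $I$ and $h$ by $O(|\eta|^2)$, and $\theta$ by $O(|\eta|)$. So this bound and the hypotheses of Step 3 persist for $c/|\eta|$ steps, with $c>0$ independent of $\eta$ and $\phi$. Thus

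$$(3.32)\qquad |\eta|\,\mathcal R(\eta)\ge c\quad\text{for small }\eta\neq0 .$$

*Step 5: Conclusion.* Replacing $q(t)$ by $\eta^{-1}q(t/\eta)$ shows that $|\eta|\mathcal R(\eta)$ is the radius of meromorphy for the data and parameters
$$(q/\eta,\ p_\parallel/\eta^2+p_\perp/\eta),\qquad (K,\ \alpha,\ b/\eta).$$
As $\eta\to\infty$ they tend to those of the zero solution, which is entire. Hence $|\eta|\mathcal R(\eta)\to\infty$.

By (L2), the function $-\log(|\eta|\mathcal R_*(\eta))$ is subharmonic on $\mathbb C\setminus\{0\}$ or identically $-\infty$. By (3.32) it is bounded above near $0$, so this singularity is removable. It tends to $-\infty$ at infinity. By the maximum principle it is identically $-\infty$.

In particular $\mathcal R(1)=\infty$, so all solutions with data in $\Omega$ are meromorphic in $\mathbb C$. Applying (L2) to complex lines of initial data through $\Omega$ extends this to all data. ∎

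### 3.6. Proof of Proposition 8

Again it suffices to consider a solution holomorphic near $t=0$.

*Step 1: A Lax pair.* Let $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ be the complexified Kantor–Koecher–Tits algebra of $J$. It contains copies $x^-,x^0,x^+$ of $J_{\mathbb C}$ with $[x^0,z^\pm]=\pm2(xz)^\pm$. Also $[x^+,z^-]=(xz)^0$ whenever $x$ and $z$ are polynomials in one element.

If $R=0$, we use the adjoint representation of $\mathfrak g$ and put $\beta=m=0$ below. If $R\ne0$, we identify $J$ with $\rho(J)$ and realize $\mathfrak g$ as the matrices
$$\begin{pmatrix}a&x\\ z&-a^T\end{pmatrix},\qquad x,z\in J_{\mathbb C},\quad a\in J_{\mathbb C}+[J_{\mathbb C},J_{\mathbb C}].$$
Here $x^+$ and $z^-$ are the off-diagonal blocks, and $x^0=\operatorname{diag}(x,-x)$.

This algebra is defined over $\mathbb R$ and stable under transposition, so the trace form is nondegenerate on it. Let $\Pi$ be the orthogonal projection onto $\mathfrak g$. It commutes with $\operatorname{ad}\mathfrak g$, and $\Pi(CX)=\Pi(XC)$ whenever $C$ commutes with $\mathfrak g$, as $K$ does.

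Let $\beta$ be the trace-orthogonal projection of $yy^T$ on $J_{\mathbb C}$. Since $J$ is simple, $\mu(y)$ is a constant multiple of $\beta$. We rescale $y$ so that $\mu(y)=4\beta$. Put
$$\mathcal M=1^++(2u+\lambda)^-,\qquad \Xi=\begin{pmatrix}y\dot y^T&-yy^T\\ \dot y\dot y^T&-\dot yy^T\end{pmatrix},\qquad m=\Pi\big((\lambda-K)^{-1}\Xi\big).$$
The second equation of (2.2) gives $\dot\Xi=[\mathcal M-(\lambda-K)1^-,\Xi]$. Therefore
$$\dot m=[\mathcal M,m]-[1^-,\Pi\Xi]=[\mathcal M,m]-\beta^0-\dot\beta^- .$$
Put $\hbar=\alpha/2$ and
$$\mathcal L=(\lambda-u)^++\tfrac12\dot u^0+\big(\lambda^2+\lambda u+u^2+\beta+\hbar t+\tfrac12c\big)^-+m .$$
Then

$$(3.33)\qquad \dot{\mathcal L}-\hbar\,\partial_\lambda\mathcal M=[\mathcal M,\mathcal L].$$

Indeed, after the equation for $m$ is subtracted, the components in $\mathfrak g_{\pm1}$ are identities, and the component in $\mathfrak g_0$ is the first equation of (2.2).

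Note that $\mathcal M-\mathcal L/\lambda$ is holomorphic at $\lambda=\infty$, with value $u^-$.

*Step 2: A factorization.* Let $\Psi(t,\lambda)$ solve $\dot\Psi=\mathcal M\Psi$ with $\Psi(0,\lambda)=1$. For small $t$ it is entire in $\lambda$. By (3.33),
$$\hbar\,\partial_\lambda\Psi=\mathcal L(t,\lambda)\Psi-\Psi\mathcal L(0,\lambda),$$
since the difference of the two sides solves the same linear equation as $\Psi$ and vanishes at $t=0$.

Fix $t_*>0$ and take $r$ large. For $|t|<t_*$ and $|\lambda|\ge r$, put $\lambda(s)=\lambda\sqrt{1+2\hbar(t-s)/\lambda^2}$. Let $G(t,\lambda)$ be the value at $s=t$ of the solution of
$$\frac{dG}{ds}=-\frac{\mathcal L(0,\lambda(s))}{\lambda(s)}\,G,\qquad G|_{s=0}=1 .$$
It depends only on the initial data, and it is holomorphic and invertible for all $|t|<t_*$.

Since $d\lambda/ds=-\hbar/\lambda(s)$, the product $\chi=\Psi(s,\lambda(s))\,G$ satisfies
$$\frac{d\chi}{ds}=\Big(\mathcal M-\frac{\mathcal L}{\lambda}\Big)(s,\lambda(s))\,\chi .$$
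So for small $t$ the function $\Psi G$ is holomorphic in $|\lambda|\ge r$, including $\infty$. Its value there is $g=\exp S^-$, where $S=\int_0^tu$.

*Step 3: Continuation.* Let $P_-$ be the projection of $L^2(|\lambda|=r)$ onto the negative Fourier modes. For small $t$, the function $\psi=g^{-1}\Psi G-1$ lies in its range, and $(1+\psi)G^{-1}=g^{-1}\Psi$ is entire in $\lambda$. Hence
$$P_-(\psi G^{-1})=-P_-(G^{-1}).$$
The Toeplitz operator on the left is Fredholm, holomorphic in $|t|<t_*$, and equal to the identity at $t=0$. By the analytic Fredholm theorem $\psi$ extends meromorphically to $|t|<t_*$. By Cauchy's formula so does $\hat\Psi=g^{-1}\Psi$, for $|\lambda|<r$.

The $\mathfrak g_0$-component of $(\partial_t\hat\Psi)\hat\Psi^{-1}=g^{-1}\mathcal Mg-u^-$ is $S^0$. So $S$, $u=\dot S$, $g$ and $\Psi$ are meromorphic. Finally, since $K$ commutes with $\Psi$,
$$\begin{pmatrix}y(t)\\ \dot y(t)\end{pmatrix}=\frac1{2\pi i}\oint\Psi(t,\lambda)(\lambda-K)^{-1}\begin{pmatrix}y(0)\\ \dot y(0)\end{pmatrix}d\lambda ,$$
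where the contour surrounds the spectrum of $K$. So $y$ is meromorphic too. As $t_*$ was arbitrary, Proposition 8 follows, and with it Theorem 1. ∎
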